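\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\Egn}{\mathbb{E}_{\rm WP}^{g,n}}
\newcommand{\Probgn}{\mathrm{Prob}_{\rm WP}^{g,n}}
\DeclareMathOperator{\SpG}{SpG}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem*{def*}{Definition}

\begin{document}

\title[Convergence rates of spectral gaps]{Convergence rates of spectral gaps for random hyperbolic surfaces with not many cusps}
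\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how fast the spectral gap of a Weil-Petersson random hyperbolic surface in $\M_{g,n}$ approaches $\frac14$. If $n=O(g^\alpha)$ with $\alpha\in[0,\frac12)$, we show that a random surface has no eigenvalue in $(0,\frac14-g^{-\beta})$ for any $\beta<\min\{\frac29,\frac{2(1-\alpha)}7,1-2\alpha\}$. Closed surfaces are included. The exponent is optimal for $\alpha>\frac5{12}$: when $g^{5/12}\log g\le n=o(\sqrt g)$, the distance from the gap to $\frac14$ has exact order $n^2/g$, and the rescaled eigenvalues below $\frac14$ converge to a Poisson process.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a complete hyperbolic surface of finite area, with genus $g$ and $n\ge0$ cusps. Below $\frac14$, the spectrum of its Laplacian consists of finitely many eigenvalues, starting with the simple eigenvalue $0$. The \emph{spectral gap} $\SpG(X)$ is the infimum of the non-zero spectrum. We choose $X$ in the moduli space $\M_{g,n}$ according to the Weil-Petersson probability measure $\Probgn$ and let $g\to\infty$.

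For closed surfaces, Mirzakhani \cite{Mir13} proved that the gap stays away from $0$ with probability tending to $1$. Wu-Xue \cite{WX22} and Lipnowski-Wright \cite{LW24} obtained $\frac3{16}-\epsilon$, and Anantharaman-Monk \cite{AM23,AM25} reached $\frac14-\epsilon$. Hide-Macera-Thomas \cite{HMT25} then proved the bound $\frac14-O(g^{-c})$ for an unspecified $c>0$.

For $n=O(g^\alpha)$ with $\alpha<\frac12$, after the works of Hide \cite{Hid23} and Shen-Wu \cite{SW22}, He-Wu-Xue \cite{HWX26} showed that
\[
\lim_{g\to\infty}\Probgn\left(\SpG(X)>\frac14-\left(\frac1{6(1-\alpha)}\right)^2-\epsilon\right)=1.
\]
Shen-Wu conjectured the bound $\frac14-\epsilon$ for all $n=o(\sqrt g)$. This has been proved by Huang \cite{Hua26} and by He-Hide-Macera-Thomas-Wu-Zhang \cite{HHMTWZ}. The second paper gives the strongest known estimate: for an unspecified $c>0$,
\begin{equation}\label{eq known}
\lim_{g\to\infty}\Probgn\left(\SpG(X)\ge\frac14-\left(\frac{1+n^2}g\right)^c\right)=1.
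\end{equation}

It remains to find the true size of $\frac14-\SpG(X)$. Our first result is an explicit rate for every $n=o(\sqrt g)$.

\begin{theorem}\label{thm main-1}
If $n=o(\sqrt g)$ and $a(g)\to\infty$, then
\[
\lim_{g\to\infty}\Probgn\left(\SpG(X)>\frac14-a(g)\frac{n^2}g-(\log g)^2\left(g^{-\frac29}+\Big(\frac ng\Big)^{\frac27}\right)\right)=1.
\]
In particular, if $n=O(g^\alpha)$ with $\alpha\in[0,\frac12)$, then $\SpG(X)>\frac14-g^{-\beta}$ with probability tending to $1$ for every
\[
\beta<\min\left\{\frac29,\ \frac{2(1-\alpha)}7,\ 1-2\alpha\right\}.
\]
\end{theorem}

\noindent Thus \eqref{eq known} holds for every $c<\frac29$. To our knowledge no explicit exponent was available before, even for closed surfaces. The term $n^2/g$ dominates for $\alpha>\frac5{12}$. There the estimate is optimal, and we determine the limit law.

\begin{theorem}\label{thm main-2}
Assume $g^{5/12}\log g\le n=o(\sqrt g)$. As $\lambda$ runs over the eigenvalues of $X$ in $(0,\frac14)$ with multiplicity, the points
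\[
\frac{n^2}{8\pi^2g\,(\frac14-\lambda)}
\]
converge in distribution to the Poisson process of intensity $1$ on $[0,\infty)$. In particular, for every $t>0$,
\[
\lim_{g\to\infty}\Probgn\left(\SpG(X)>\frac14-t\,\frac{n^2}g\right)=\exp\left(-\frac1{8\pi^2t}\right).
\]
\end{theorem}

Both theorems rest on a bound for the number $\cN(\epsilon)$ of eigenvalues in $(0,\frac14-\epsilon]$. Put
\begin{equation}\label{eq def E}
E(T)=\frac{T^{9/2}+nT^{7/2}}g+\frac{n^3T^{9/2}}{g^2}.
\end{equation}

\begin{theorem}\label{thm count}
There is a universal $C>0$ such that for all $g\ge2$, $n\ge0$ and $0<\epsilon<\frac14$,
\[
\Egn[\cN(\epsilon)]\le C\left(\frac{n^2}{g\epsilon}+E\Big(\frac{\log g}\epsilon\Big)\right).
\]
\end{theorem}

\begin{rem*}
We do not determine the optimal rate for $\alpha<\frac5{12}$, and we do not expect Theorem \ref{thm main-1} to be optimal there. For closed surfaces the expected exponent is $\frac23$ (see \cite{HMT25}), while we prove $\frac29$.
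\end{rem*}

\noindent\textbf{Related Works.}
\begin{itemize}
\item \textbf{Fixed windows.} Huang \cite{Hua26} proved that $\Egn[\cN(\epsilon)]$ has order $(n+1)^2/g$ when $\epsilon$ is fixed and $g\ge C_\epsilon(n+1)^2$.
\item \textbf{The critical regime.} For $n\asymp\sqrt g$, Wang et al.\ \cite{W+26} showed that the spectrum in $(0,\frac14)$ converges to a Poisson process generated by pants with two cusps. Theorem \ref{thm main-2} shows that these pants govern the gap far below that regime. They also expand $V_{g,n}$ uniformly in $n$ with single-factorial remainders. Our Theorem \ref{thm volume} has similar precision and allows many long boundaries.
\item \textbf{The polynomial method.} It is due to Chen, Garza-Vargas, Tropp and van Handel \cite{CGTvH}, was developed in \cite{CGvH,MPvH}, and was brought to this model in \cite{HMT25}. We use the spectral side of the trace formula as a signed measure, as in \cite{HHMTWZ}, and the polynomial dependence of the coefficients on $n$, as in \cite{Hua26}.
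\end{itemize}

\noindent\textbf{Proof Sketch.}
To detect eigenvalues below $\frac14-\epsilon$ we use a test function $\varphi(\sqrt\Delta)$ which only sees geodesics of length at most $T\asymp\epsilon^{-1}\log g$. There are four steps.

First, the expected trace divided by $g$ is exponentially close to a holomorphic function of $(\frac ng,\frac1g)$ as soon as $g\ge C(T+n)$. The expansion in \cite{HHMTWZ} needs $g\ge C(n+1)T^C$. We reach the linear threshold by treating the recursions for intersection numbers as one contracting linear system. Interpolation in the genus then gives an expansion with small parameter $T^2(T+n)/g$.

Second, the errors in this expansion are proportional to an a priori bound for the spectral density below $\frac14+\frac1T$. We apply the expansion to that density itself and improve the a priori bound from $O(1)$ to $O(T^{-3/2})$.

Third, the coefficient of $n^2/g$ is an average over pants with two cusps, which we evaluate with their Selberg zeta functions. A pair of pants with boundary length $L$ contributes one eigenvalue, close to $\frac14-e^{-L/2}$.

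Finally, we show that such a pair of pants really produces an eigenvalue of $X$. Its eigenfunction decays too slowly to be cut off inside $X$. We compare instead the spectral measures seen from a cusp, by a second moment argument.

\vspace{1ex}
\noindent\textbf{Notations.}
The letters $C,c$ denote positive universal constants which may change from line to line. We write $f\prec h$ or $f=O(h)$ for $|f|\le Ch$, and $f\asymp h$ if $f\prec h\prec f$. For a vector $\bL$ we write $|\bL|=\sum L_i$ and $\bL\,d\bL=\prod L_i\,dL_i$.

\vspace{1ex}
\noindent\textbf{Plan of the Paper.}
Section \ref{sec prelim} collects background. Sections \ref{sec volumes} and \ref{sec sums} give the expansions of volumes and of geodesic sums. Section \ref{sec trace} sets up the trace formula, and Section \ref{sec density} proves the density estimate. Section \ref{sec pants} treats pants with two cusps. Theorems \ref{thm main-1} and \ref{thm count} are proved in Section \ref{sec proof-1}, and Theorem \ref{thm main-2} in Section \ref{sec proof-2}.

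\section{Preliminaries}\label{sec prelim}

\subsection{Volumes and intersection numbers}
Let $V_{g,p}(\bL)$ be the Weil-Petersson volume of the moduli space $\M_{g,p}(\bL)$ of surfaces with boundary lengths $\bL$, where length $0$ means a cusp, and let $V_{g,p}=V_{g,p}(\mathbf 0)$. Moduli spaces are measured as orbifolds. The type $(g,p)$ is \emph{stable} if $2g-2+p\ge1$. By \cite{Mir07},
\begin{equation}\label{eq poly}
V_{g,p}(\bL)=\sum_{\mathbf e}[\tau_{e_1}\cdots\tau_{e_p}]_{g,p}\prod_{t=1}^p\frac{(L_t/2)^{2e_t}}{(2e_t+1)!}.
\end{equation}
A bracket is zero if its type is unstable, if some $e_t<0$, or if $|\mathbf e|>3g-3+p$.

\begin{lemma}\label{lem known}
\begin{enumerate}
\item \cite[Lemma 3.2]{Mir13} For all stable types, $0\le[\tau_{\mathbf e}]_{g,p}\le V_{g,p}$ and $V_{g,p+1}\asymp(2g-2+p)V_{g,p}$. If $p\ge2$, then $V_{g-1,p+2}\le V_{g,p}$.
\item \cite[Theorems 1.2 and 1.8]{MZ15} There is $C_*>0$ such that for $p=o(\sqrt g)$,
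\[
V_{g,p}\sim C_*\,g^{-1/2}(2g-3+p)!\,(4\pi^2)^{2g-3+p}.
\]
\item \cite[Lemma B.1]{HWX26}, \cite[Lemma A.4]{Hid23} For $p=o(\sqrt g)$,
\begin{gather*}
\frac{V_{g,p}(\bL)}{V_{g,p}}=\left(1+O\Big(\frac{p|\bL|^2}g\Big)\right)\prod_t\frac{\sinh(L_t/2)}{L_t/2},\\
\sum_{h,a}\binom pa V_{h,a+1}V_{g-h,p-a+1}\prec\frac{1+p^2}gV_{g,p},
\end{gather*}
where the sum is over pairs of stable types.
\end{enumerate}
\end{lemma}

Parts (1) and (2) imply, for all stable types,
\begin{gather}
V_{g,p}(\bL)\le V_{g,p}\prod_t\frac{\sinh(L_t/2)}{L_t/2},\qquad V_{g,p}\prec(4\pi^2)^{2g-2+p}(2g-2+p)!,\label{eq upper}\\
V_{g-j,n+2j-r}\le C^{r+1}g^{-r}V_{g,n}\qquad(g\ge2,\ j,r\ge0),\label{eq ratio}\\
V_{g,n}\ge e^{-Cn}g^{-C}(4\pi^2)^{2g-2+n}(2g-2+n)!\qquad(g\ge2,\ n\le g).\label{eq lower}
\end{gather}

We use three recursions, all recalled in \cite{MZ15}. The first two are
\begin{align}
[\tau_1\tau_0^{p-1}]_{g,p}&=V_{g-1,p+2}+6\sum_{g_1+g_2=g}\sum_a\binom{p-2}aV_{g_1,a+2}V_{g_2,p-a}\quad(p\ge2),\tag{I}\label{rec I}\\
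(2g-2+p)V_{g,p}&=\sum_{l\ge1}c_l[\tau_l\tau_0^p]_{g,p+1},\qquad c_l=\frac{(-1)^{l-1}l\pi^{2l-2}}{2(2l+1)!}.\tag{II}\label{rec II}
\end{align}
The third is Mirzakhani's recursion in difference form. Put $a_l=(1-2^{1-2l})\zeta(2l)$ for $l\ge0$, $a_{-1}=0$, and $b_l=a_l-a_{l-1}$. Then $0<b_l\prec4^{-l}$ by \cite[Lemma 2.2]{MZ15}. For $I\subset\{2,\dots,p\}$ write $\tau_I=\prod_{t\in I}\tau_{e_t}$, and let $I^c$ be the complement in $\{2,\dots,p\}$. If $2g-2+p\ge2$, then
\begin{equation}\tag{III}\label{rec III}
\begin{aligned}
&[\tau_{e_1}\tau_{e_2}\cdots\tau_{e_p}]_{g,p}-[\tau_{e_1+1}\tau_{e_2}\cdots\tau_{e_p}]_{g,p}\\
&=\sum_{l\ge0}b_l\Big(8\sum_{t=2}^p(2e_t+1)[\tau_{e_1+e_t+l-1}\tau_{\{t\}^c}]_{g,p-1}\\
&\qquad+16\sum_{k_1+k_2=e_1+l-2}[\tau_{k_1}\tau_{k_2}\tau_{e_2}\cdots\tau_{e_p}]_{g-1,p+1}\\
&\qquad+16\sum_{k_1+k_2=e_1+l-2}\ \sum_{g_1+g_2=g}\sum_I[\tau_{k_1}\tau_I]_{g_1,|I|+1}[\tau_{k_2}\tau_{I^c}]_{g_2,|I^c|+1}\Big).
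\end{aligned}
\end{equation}

Decompositions without a dominant piece are exponentially rare. The next lemma is a variant of \cite[Lemma 2.8]{HHMTWZ} which allows linearly many cusps and pieces.

\begin{lemma}\label{lem split}
For every $\eta>0$ there is $\theta>0$ with the following property. Let $g\ge1/\theta$ and $n\le\theta g$. Let $(g_t,p_t)$, $1\le t\le s$, be stable types with $p_t\ge1$ and $p=\sum p_t\le\theta g$. Put $r_t=2g_t-2+p_t$, and assume $\sum r_t\le2g-2+n$ and $\sum r_t-\max r_t\ge\eta g$. Then
\[
\frac{p!}{\prod p_t!}\prod_tV_{g_t,p_t}\le s!^2e^{-\eta g/2}V_{g,n}.
\]
\end{lemma}
\begin{proof}
Let $N=2g-2+n$. Multinomial coefficients are supermultiplicative and $r_t+2=p_t+2g_t$, so
\[
\frac{p!}{\prod p_t!}\cdot\frac{(\sum2g_t)!}{\prod(2g_t)!}\le\frac{(\sum r_t+2s)!}{\prod(r_t+2)!}\le\frac{(N+2s)!}{\prod r_t!}.
\]
The second factor on the left is at least $2^{\sum2g_t-\max2g_t}\ge2^{\eta g-p}$. Also $(N+2s)!\le N!\,s!^2(5eg/s)^{2s}$. By \eqref{eq upper} and \eqref{eq lower}, the quantity to be estimated is at most
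\[
s!^2\,2^{-\eta g}V_{g,n}\cdot e^{C(n+p)}g^C(5eg/s)^{2s}.
\]
Since $s\le p\le\theta g$, the last three factors are $e^{o(g)}$ as $\theta\to0$.
\end{proof}

\subsection{Mirzakhani's Integration Formula}
Let $g\ge3$, and let $\Gamma$ be an ordered multicurve with $k$ oriented components. Let $\M(\Gamma,\bL)$ be the product of the moduli spaces of the complementary pieces, with boundary lengths $\bL$. If $F$ is a function of the cut surface, then
\[
\int_{\M_{g,n}}\sum_{\Gamma'\in\mathrm{Mod}_{g,n}\cdot\Gamma}F(X\setminus\Gamma')\,dX=\int_{\R_{\ge0}^k}\Big(\int_{\M(\Gamma,\bL)}F\Big)\,\bL\,d\bL.
\]
See \cite[Theorem 7.1]{Mir07} and \cite{AM23}.

\subsection{Counting geodesics}
A connected finite area hyperbolic surface $Z$ with geodesic boundary has
\begin{equation}\label{eq geod count}
O(|\chi(Z)|e^t)\ \text{ primitive closed geodesics of length at most }t,
\end{equation}
and those of length at most $1$ are simple and disjoint \cite[Theorem 4.1.6 and Lemma 6.6.4]{Bus10}.

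By the integration formula, the expected number of simple closed geodesics of length at most $t$ is $\int_0^t\ell\,U(\ell)\,d\ell$ for a non-decreasing function $U$. At $t=1$ this is at most $3g-3+n$. Hence for all $g\ge2$, $n\ge0$ and $t\le1$,
\begin{equation}\label{eq short}
\Egn\big[\#\{\gamma\text{ primitive};\ \ell_\gamma\le t\}\big]\prec(g+n)t^2.
\end{equation}

\section{Weil-Petersson volumes}\label{sec volumes}
For $q\ge1$ let
\[
\Omega_q=\{(u,v)\in\mathbb C^2;\ |u|\le c,\ |v|\le c/q\},
\]
where $c$ is a small universal constant which we may decrease finitely many times. In this section we prove the following.

\begin{theorem}\label{thm volume}
Let $q\ge1$ and $j,r,k\ge0$ be integers, let $\bL\in\R^k_{\ge0}$, and put $M=C^{1+j+r}e^{|\bL|}$. There is a holomorphic function $\mathcal V$ on $\Omega_q$, depending polynomially on $\bL$, such that $|\mathcal V|\le M$ and
\[
\left|g^r\,\frac{V_{g-j,n+2j-r}(\bL,0,\dots,0)}{V_{g,n}}-\mathcal V\Big(\frac ng,\frac1g\Big)\right|\le2^{-q}M
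\]
whenever $(\frac ng,\frac1g)\in\Omega_q$ and the numerator is defined. Moreover,
\[
\Big|\mathcal V(0,0)-(8\pi^2)^{-r}\prod_t\frac{\sinh(L_t/2)}{L_t/2}\Big|\le2^{-q}M.
\]
\end{theorem}

\begin{proof}
For bounded $q$ we may take $\mathcal V=0$, so assume that $q$ is large.

\emph{Step 1: the unknowns.} An \emph{index} is a triple $\xi=(i,j,\bd)$, where $i,j\ge0$ and $\bd$ is a finite non-decreasing list of positive integers. Let $k(\bd)$ be its length, $|\xi|=i+j+|\bd|$, and $p=n+2+2j-i$. Call $\xi$ \emph{admissible} for $(g,n)$ if $(g-j,p)$ is stable and $p\ge k(\bd)$. In that case set
\[
x_\xi=g^i\,\frac{[\tau_\bd\tau_0^{p-k(\bd)}]_{g-j,p}}{V_{g,n+2}}.
\]
By \eqref{eq ratio}, $0\le x_\xi\le C^{i+1}$. Let $W_\xi=\Theta^{i+j}2^{|\bd|}$, where $\Theta$ is a large universal constant. Then
\begin{equation}\label{eq apriori x}
x_\xi\prec2^{-|\xi|}W_\xi.
\end{equation}
We use the norm $\|y\|=\sup_\xi|y_\xi|/W_\xi$.

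\emph{Step 2: the equations.} Put $u=n/g$ and $v=1/g$, and let $\xi$ be admissible with $|\xi|\le q$. Recursions \eqref{rec I}, \eqref{rec II} and \eqref{rec III} give respectively the last three of the equations
\begin{equation}\label{eq system}
\begin{aligned}
x_{0,0,\emptyset}&=1,\\
x_{0,j,\emptyset}&=x_{0,j-1,(1)}-R_\xi&&(j\ge1),\\
x_{i,j,\emptyset}&=(2+u-iv)^{-1}\textstyle\sum_{l\ge1}c_l\,x_{i-1,j,(l)}&&(i\ge1),\\
x_{i,j,\bd}&=x_{i,j,\bd^-}-R_\xi&&(\bd\ne\emptyset).
\end{aligned}
\end{equation}
Here $\bd^-$ is obtained by lowering the first entry of $\bd$ by one and discarding it if it becomes zero. The remainder $R_\xi$ is the sum in \eqref{rec I} or the right side of \eqref{rec III}, suitably normalized. Its terms are of three kinds.
\begin{enumerate}
\item[(a)] The first line of \eqref{rec III} gives unknowns $x_{i+1,j,\bd'}$ with $|\bd'|\le|\bd|+l$. For fixed $l$ their coefficients have total size $O(b_l|v|(|n|+q))$. The $p-k(\bd)$ terms with $e_t=0$ are equal, so the coefficients are affine in $n$.
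\item[(b)] The second line gives unknowns $x_{i+1,j+1,\bd'}$ with $|\bd'|\le|\bd|+l$. Their coefficients have total size $O(b_l|v|(q+l))$.
\item[(c)] The other terms are products of two brackets. Let $(g_1,p_1)$ be the type of the factor with smaller $r=2g_1-2+p_1$. We regard this factor as a coefficient, of size at most $C^rr!$, and the other factor as an unknown. Put $r'=r$ in \eqref{rec I} and $r'=r+1$ in \eqref{rec III}. The term carries the power $v^{r'}$. In its unknown, $i$ is raised by $r'$, $j$ by at most $r$, and $|\bd|$ by at most $l$. For given $r$ there are $O(r^2)$ choices of $g_1$ and of the index $k_1$ in the small factor.
\end{enumerate}
In (c), the small factor receives $a\le r'$ of the old marked points. Once we know which entries of $\bd$ it receives, the number of choices is a binomial coefficient $\binom{n+n_0}b$ with $b\le a$ and $n_0\prec q$. For $r\le q$ and complex $n$, the absolute values of these polynomials add up to at most $(|n|+Cq)^a/a!$. Since $r!/a!\le r^{r'-a}$, the coefficients in (c) with given $r\le q$ and $l$ are polynomials in $(u,v)$ of total size
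\begin{equation}\label{eq split coef}
O\big(b_l\,(C(|u|+q|v|))^{r'}\big).
\end{equation}
In \eqref{rec I} we read $l=0$.

\emph{Step 3: a contraction.} Write down \eqref{eq system} for all indices with $|\xi|\le q$, admissible or not, with $n=u/v$. Delete each term whose unknown has $|\xi'|>q$. This removes in particular all products with $r>q$. We get a finite linear system
\[
y=\mathbf 1_{(0,0,\emptyset)}+\mathcal K(u,v)\,y,
\]
with $\mathcal K$ holomorphic on $\Omega_q$. The terms displayed in \eqref{eq system} form an operator of norm at most $\max\{\frac12,C/\Theta\}=\frac12$. By (a), (b), \eqref{eq split coef} and $\sum(l+1)b_l2^l<\infty$, the terms $R_\xi$ form an operator of norm $O(\Theta^Cc)$. So $\|\mathcal K\|\le\frac34$ if $c$ is small. The solution $y(u,v)$ is then holomorphic on $\Omega_q$, and $\|y\|\le4$. Put $y_\xi=0$ for $|\xi|>q$.

\emph{Step 4: comparison.} Fix integers $g,n$ with $(\frac ng,\frac1g)\in\Omega_q$. We claim that in each admissible row the deleted terms, evaluated at $x$, add up to $O(2^{-q}W_\xi)$.

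For all deleted terms except the products with $r>q$, this follows from \eqref{eq apriori x} and the norm bounds of Step 3. For $r>q$, the computation leading to \eqref{eq split coef} and the bound $x_{\xi'}\le C^{i'+1}$ show that the products with given $r$ contribute at most $C^{i+1}(C(n+r)/g)^{r'}$. If $\eta$ and $c$ are small universal constants, the sum over $q<r\le\eta g$ is $O(2^{-q}W_\xi)$. For $r>\eta g$ we apply Lemma \ref{lem split}, with $s=2$, to the type being split. These products contribute at most $g^Ce^{-\eta g/4}C^{i+1}$, which is $O(2^{-q}W_\xi)$ because $q\le cg$. This proves the claim.

An admissible row has coefficient zero at each non-admissible unknown, since the corresponding number of choices of marked points is zero. So we may restrict the system to admissible indices, and the contraction property gives
\begin{equation}\label{eq x-y}
|x_\xi-y_\xi(\tfrac ng,\tfrac1g)|\prec2^{-q}W_\xi.
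\end{equation}
For $|\xi|>q$ the same bound holds by \eqref{eq apriori x}.

\emph{Step 5: conclusion.} By \eqref{eq poly},
\[
g^r\,\frac{V_{g-j,n+2j-r}(\bL,\mathbf 0)}{V_{g,n}}=\frac1{x_{2,0,\emptyset}}\sum_{\mathbf e\in\mathbb Z_{\ge0}^k}x_{r+2,j,\mathbf e}\prod_t\frac{(L_t/2)^{2e_t}}{(2e_t+1)!},
\]
where $\mathbf e$ is identified with the list of its non-zero entries. Define $\mathcal V$ by replacing $x$ with $y$. Letting $g\to\infty$ in \eqref{eq x-y} gives $y_{2,0,\emptyset}(0,0)=(8\pi^2)^{-2}+O(2^{-q})$. By the Schwarz lemma, $|y_{2,0,\emptyset}|$ is bounded below on $\Omega_q$ after we decrease $c$. Also $x_{2,0,\emptyset}\asymp1$. The first two assertions now follow from $\sum_e2^e(L/2)^{2e}/(2e+1)!\le e^L$. The last follows by letting $g\to\infty$ with $n$ fixed and using Lemma \ref{lem known}.
\end{proof}

\section{Expansion of geodesic sums}\label{sec sums}
A \emph{two-cusp pants} in $X$ is a subsurface of genus $0$ with two cusps and one geodesic boundary. The one with boundary length $L$ is denoted by $P_L$. If a complete geodesic $\alpha$ has both ends in a cusp, let $\ell_\alpha$ be its length between its first and last crossings of the horocycle of length $1$. Distinct lifts of the region bounded by this horocycle have disjoint interiors. So each cusp carries $O(e^t)$ such geodesics with $\ell_\alpha\le t$.

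\begin{def*}
A \emph{configuration of type A} is an oriented primitive closed geodesic $\gamma$. A \emph{configuration of type B} is a triple $(P,\alpha_1,\alpha_2)$. Here $P$ is a two-cusp pants, and $\alpha_1,\alpha_2$ are oriented complete geodesics, not contained in $P$, whose four ends lie in one cusp of $P$. The \emph{lengths} of a configuration are $\ell_\gamma$, respectively $(\ell(\partial P),\ell_{\alpha_1},\ell_{\alpha_2})$.

A \emph{statistic of range $T\ge1$} is a sum $F(X)=\sum\psi(\text{lengths})$ over the configurations of one type. The Borel function $\psi$ satisfies $\psi\prec e^{2T}$ and vanishes when some length exceeds $T$.
\end{def*}

\begin{proposition}\label{prop sums}
Let $F$ be a statistic of range $T$. There is a holomorphic function $\cF=\sum\cF_{ab}u^av^b$ on $\Omega_T$ such that $|\cF|\le e^{CT}$ and
\[
\left|\frac1g\Egn[F]-\cF\Big(\frac ng,\frac1g\Big)\right|\le e^{-T}\qquad\text{whenever }\Big(\frac ng,\frac1g\Big)\in\Omega_T.
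\]
For type B, $\cF_{ab}=0$ when $a+b\le2$. For type A, $\cF_{00}=\cF_{10}=0$ and
\begin{align*}
\cF_{01}&=\int_0^\infty\psi(\ell)\frac{4\sinh^2(\ell/2)}\ell\,d\ell+O(e^{-T}),\\
\cF_{20}&=\frac1{8\pi^2}\int_0^\infty\sum_{\gamma\subset P_L}\psi(\ell_\gamma)\sinh\frac L2\,dL+O(e^{-T}).
\end{align*}
The sum is over all oriented primitive closed geodesics of $P_L$, the boundary included.
\end{proposition}

\begin{proof}
\emph{Step 1: the subsurface of a configuration.} Let $K$ be the union of the members of a configuration with lengths at most $T$. It is connected. The components of $X\setminus K$ have locally convex piecewise geodesic boundaries, of total length at most $5T$. A component with negative Euler characteristic contains its convex core. The core has geodesic boundary, no longer than the boundary of the component, and the rest of the component consists of possibly degenerate annuli.

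Hyperbolic discs, once-punctured discs and annuli have area at most their perimeter. So the complement $Y$ of all the cores has area $O(T)$; compare \cite[Proposition 59]{NWX23}. Unless $K$ is a simple closed geodesic, it does not lie in an annulus, and $Y$ is a connected subsurface with embedded geodesic boundary and $1\le|\chi(Y)|\prec T$.

Suppose that $K$ is not a simple non-separating geodesic. As in \cite{HHMTWZ}, let $W$ be a core with the largest $|\chi|$, and let $Z$ be the closure of $X\setminus W$. Then $Z$ is connected, it contains $K$, and $\ell(\partial Z)\le5T$. Let $Z$ have genus $h$, $k\ge1$ boundary geodesics and $a$ cusps. Put
\[
r=|\chi(Z)|=2h-2+k+a,\qquad j=h+k-1.
\]
Then $a,j\le r+1$, and $W$ has type $(g-j,n+2j-r)$.

Conversely, let $Z$ be such a subsurface with connected complement and $r<g-1$. A configuration leads to $Z$ if and only if $K\subset Z$ and each boundary geodesic of $Z$ either lies in $K$ or is cut off from the rest of $Z$ by $K$, with an annulus in between. This condition only involves $Z$. Let $\Psi_{h,k,a}(\bL)$ be the integral over $\M_{h,k+a}(\bL,\mathbf 0)$ of the total weight of these configurations. By \eqref{eq geod count} there are at most $re^{CT}$ of them with lengths at most $T$. So by \eqref{eq upper},
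\[
|\Psi_{h,k,a}(\bL)|\le e^{CT}C^rr!\,\mathbf 1_{|\bL|\le5T}.
\]

\emph{Step 2: the expansion.} Let $\eta$ be a small universal constant and $v=1/g$. The integration formula gives
\begin{equation}\label{eq decomposition}
\begin{aligned}
\frac1g\Egn[F]={}&v\int_0^T\psi(\ell)\frac{V_{g-1,n+2}(\ell,\ell,\mathbf 0)}{V_{g,n}}\,\ell\,d\ell+\mathrm{Rem}\\
&+\sum_{\substack{h,k,a\\1\le r\le\eta g}}\frac{v^{r+1}}{k!}\binom na\int\Psi_{h,k,a}(\bL)\,\frac{g^rV_{g-j,n+2j-r}(\bL,\mathbf 0)}{V_{g,n}}\,\bL\,d\bL.
\end{aligned}
\end{equation}
The first term counts simple non-separating geodesics and is absent for type B. The term $\mathrm{Rem}$ counts the configurations with $r>\eta g$.

Since $a\le r+1$, the expression $v^{r+1}\binom{u/v}a$ is a homogeneous polynomial of degree $r+1$ in $(u,v)$, and
\[
r!\left|v^{r+1}\binom{u/v}a\right|\le(|u|+(r+1)|v|)^{r+1}.
\]
Also
\begin{equation}\label{eq simplex}
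\int_{|\bL|\le5T}\bL\,d\bL=\frac{(5T)^{2k}}{(2k)!}\le e^{5T},
\end{equation}
and there are $O(r^2)$ triples $(h,k,a)$ with given $r$.

Let $q=\lceil C_1T\rceil$. Define $\cF$ by keeping the first term of \eqref{eq decomposition} and the terms with $r\le q$, with $n=u/v$ and with each volume ratio replaced by the function $\mathcal V$ of Theorem \ref{thm volume}. The terms with given $r$ are bounded by $e^{CT}(C(|u|+r|v|))^{r+1}$, where $C$ does not depend on $C_1$. Hence $|\cF|\le e^{CT}$ on $\Omega_q$ if $c$ is small, and the replacement costs $e^{CT}2^{-q}$. By \eqref{eq upper} and \eqref{eq ratio} the same bound holds for the true terms with $q<r\le\eta g$. If $\eta$ is small, they add up to at most $e^{CT}2^{-q}$. Choose $C_1$ so that these errors total at most $\frac12e^{-T}$. Then decrease the constant in the definition of $\Omega_T$ so that $\Omega_T$ lies in the polydisc just used.

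\emph{Step 3: the remainder.} If some configuration has $r>\eta g$, the boundaries of its cores form a multicurve of length at most $5T$ with $k\prec T$ components. It cuts $X$ into $s\le k+1$ pieces, each with $|\chi|\le2g-2+n-\eta g$.

Order the curves and the pieces, and orient the curves. A mapping class group orbit is then determined by the genera $g_t$ of the pieces and by the assignment of the $2k$ sides and $n$ cusps to the pieces. So the expected number of such multicurves is at most
\[
\sum_{k,s}\frac1{k!\,s!}\sum_{(g_t,p_t)}\frac{(2k+n)!}{\prod p_t!}\,\frac{\prod V_{g_t,p_t}}{V_{g,n}}\,e^{CT}.
\]
Here we used \eqref{eq upper} and \eqref{eq simplex}. The inner sum has at most $\binom{g+s}s^2$ terms, and $s!^2\le s\cdot k!\,s!$. Since $T,n\le cg$, Lemma \ref{lem split} bounds the total by $e^{-\eta g/4}$ when $c$ is small. As $|F|\le ge^{CT}$, we get $|\mathrm{Rem}|\le\frac12e^{-T}$.

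\emph{Step 4: the first coefficients.} For type B, $Z$ strictly contains $P$, so $r\ge2$ and only degrees at least $3$ occur. For type A, the only term of degree $1$ comes from the first term of \eqref{eq decomposition}, which is divisible by $v$. The monomial $u^2$ requires $r=1$ and $a=2$, so that $Z=P_L$. Every closed geodesic of $P_L$ is its boundary or fills it, and so satisfies the condition of Step 1. The stated values follow from the formula for $\mathcal V(0,0)$.
\end{proof}

\section{The trace formula}\label{sec trace}
A \emph{test function of type $T$} is an even entire function $\varphi$ of exponential type at most $T$, real on $\R$, such that
\[
\|\varphi\|=\sup_{x\ge0}(1+x)^8|\varphi(x)|<\infty.
\]
Let $\|\varphi\|_+$ be the same supremum over $x\ge\frac12$. By the Paley-Wiener theorem,
\[
\varphi\Big(\sqrt{\tfrac14+r^2}\Big)=\hat f(r)=\int_\R f(t)e^{irt}\,dt
\]
for an even function $f$ supported in $[-T,T]$, and $\|f\|_\infty\prec\|\varphi\|_+$. Put
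\begin{equation}\label{eq H}
H(\ell)=\sum_{m\ge1}\frac{\ell f(m\ell)}{2\sinh(m\ell/2)},\qquad\text{so that}\quad H(\ell)\prec\|\varphi\|_+\Big(1+\log_+\frac1\ell\Big).
\end{equation}

Let $\Phi(s)$ be the scattering matrix of $X$, and let $\Sigma(r)=-(\log\det\Phi)'(\frac12+ir)$. Define a signed measure $\mu_X$ on $[0,\infty)$ by
\[
\mu_X(\varphi)=\sum_{\lambda}\varphi(\sqrt\lambda)+\frac1{4\pi}\int_\R\varphi\Big(\sqrt{\tfrac14+r^2}\Big)\Sigma(r)\,dr+\frac14\tr\Phi(\tfrac12)\,\varphi(\tfrac12),
\]
where $\lambda$ runs over the $L^2$ eigenvalues. For $n=0$ only the first term is present. Selberg's trace formula \cite[Theorem 10.2]{Iwa02} reads
\begin{equation}\label{eq Selberg}
\mu_X(\varphi)=(2g-2+n)I(\varphi)+nJ(\varphi)+\sum_\gamma H(\ell_\gamma).
\end{equation}
The sum is over oriented primitive closed geodesics, and
\begin{gather*}
I(\varphi)=\frac12\int_\R\hat f(r)\,r\tanh(\pi r)\,dr,\\
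J(\varphi)=\frac{\hat f(0)}4-f(0)\log2-\frac1{2\pi}\int_\R\hat f(r)\frac{\Gamma'}\Gamma(1+ir)\,dr.
\end{gather*}
Both $I(\varphi)$ and $J(\varphi)$ are $O(\|\varphi\|_+)$.

\begin{lemma}\label{lem variation}
If the test function $\omega$ satisfies $0\le\omega\le1$ and is non-increasing on $[0,\infty)$, then $|\mu_X|(\omega)\le3\mu_X(\omega)+n$.
\end{lemma}
\begin{proof}
We use the product formula for $\det\Phi$ \cite[Chapter 11]{Iwa02}. It expresses $\Sigma(r)$ as a sum of Poisson kernels over the poles, plus a constant $2\log b_1$. Here $b_1\ge1$, because the cusp regions of area $1$ are embedded and disjoint. Only the poles $s_j\in(\frac12,1]$ contribute negatively, so
\[
\Sigma(r)\ge-\sum_j\frac{2s_j-1}{(s_j-\frac12)^2+r^2}.
\]
Each $s_j$, counted with multiplicity, corresponds to an eigenvalue $s_j(1-s_j)<\frac14$. Each kernel has integral $2\pi$, and $|\tr\Phi(\frac12)|\le n$.

Let $S=\sum_{\lambda<1/4}\omega(\sqrt\lambda)$. The negative part $\mu_X^-$ is supported in $[\frac12,\infty)$ and $\omega$ is non-increasing, so $\mu_X^-(\omega)\le\frac S2+\frac n4$. Also $S\le\mu_X(\omega)+\mu_X^-(\omega)$. Hence $\mu_X^-(\omega)\le\mu_X(\omega)+\frac n2$. Finally $|\mu_X|=\mu_X+2\mu_X^-$.
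\end{proof}

We need two families of test functions. Let $\kappa(x)$ be the multiple of $\int_{|x|}^\infty t^{-9}\sin^{10}(t/10)\,dt$ with integral $1$. It is even, entire of type $1$, decreasing in $|x|$, and comparable to $(1+|x|)^{-8}$. For $T\ge1$ put
\[
\omega_T(x)=\int_{T(x-1/2)}^{T(x+1/2)}\kappa(t)\,dt.
\]
This is a test function of type $T$ to which Lemma \ref{lem variation} applies. For $x\ge0$,
\begin{equation}\label{eq omega}
\omega_T(x)\asymp\big(1+T(x-\tfrac12)_+\big)^{-7}(1+x)^{-1}.
\end{equation}
Hence $\omega_T\prec\omega_{T'}$ for $T'\le T$. Since $\sqrt{\frac14+r^2}-\frac12\asymp\min\{r^2,|r|\}$, we also have $I(\omega_T)\prec T^{-3/2}$. By Lemma \ref{lem variation}, \eqref{eq Selberg}, \eqref{eq H} and \eqref{eq short},
\begin{equation}\label{eq trivial bound}
\Egn\big[|\mu_X|(\omega_1)\big]\prec g+n.
\end{equation}

\begin{lemma}\label{lem step}
Let $0\le a<b\le\frac12$ and $g\ge2$. There is a test function $\varphi$ of type $C\log g/(b-a)$ with $0\le\varphi\le1$ on $\R$, $\varphi\ge1-g^{-100}$ on $[0,a]$, and $(1+x)^8\varphi(x)\le g^{-100}$ for $x\ge b$.
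\end{lemma}
\begin{proof}
Let $\beta=8/(b-a)$ and $m=\lceil C\log g\rceil$. The probability density proportional to $(\sin(\beta x)/\beta x)^{2m}$ has type $2m\beta$, and its mass outside $[-t,t]$ is $O(\sqrt m\,(\beta t)^{1-2m})$. Convolve it with the indicator function of $[-\frac{a+b}2,\frac{a+b}2]$.
\end{proof}

Now let $\varphi$ have type $T$ and satisfy $\|\varphi\|\prec1$. By \eqref{eq short}, the geodesics shorter than $e^{-T}$ contribute $O((g+n)e^{-T})$ to the expectation of \eqref{eq Selberg}. The others form a statistic of range $T$. Let $\cF$ be the function given by Proposition \ref{prop sums}, which does not depend on $g$ or $n$. For fixed $n$ put
\begin{equation}\label{eq def p}
p(v)=(2+nv-2v)I(\varphi)+nvJ(\varphi)+\cF(nv,v).
\end{equation}
Then $p$ is holomorphic and bounded by $e^{CT}$ for $|v|\le c/(T+n)$, and
\begin{equation}\label{eq p approx}
\frac1g\Egn[\mu_X(\varphi)]=p\Big(\frac1g\Big)+O(e^{-T})\qquad\text{for }g\ge(T+n)/c.
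\end{equation}

\section{The spectral density near $\frac14$}\label{sec density}
From now on we write
\[
G=G(T)=T^2(T+n).
\]
The next lemma is a weighted form of the interpolation step of the polynomial method \cite{CGTvH,CGvH}.

\begin{lemma}\label{lem interpolation}
Let $T\ge1$, $\rho=c/(T+n)$ and $B\ge e^{-T}$. Let $p$ be holomorphic with $|p|\le e^{CT}$ for $|v|\le\rho$. Assume that
\[
|p(1/g)|\le B\max\{1,G/g\}^2\qquad\text{for all integers }g\ge1/\rho.
\]
Then $p(v)\prec B$ for all complex $v$ with $|v|\le c'/G$, where $c'>0$ is universal.
\end{lemma}
\begin{proof}
Take $D=\lceil C'T\rceil$ with $C'$ large. The Taylor polynomial $P$ of $p$ of degree $D$ is within $e^{-T}$ of $p$ for $|v|\le\rho/2$. Let $\delta\le\rho/2$ be a small constant multiple of $\rho$, chosen so that $16D\delta\le1$. Then $\delta/D^2\asymp1/G$.

Define a polynomial $Q$ of degree $D-1$ by
\[
Q(\delta\sin^2t)=\Big(\frac{\sin Dt}{D\sin t}\Big)^2.
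\]
Then $Q(0)=1$, and $0\le Q(v)\le\min\{1,\delta/(D^2v)\}$ on $(0,\delta]$. Set
\[
R(v)=P(v)\,Q(v)^2\,(1-v/\delta)^D,\qquad S=\max_{[0,\delta]}|R|.
\]
The degree of $R$ is at most $4D$. By the hypothesis, $R(1/g)\prec B$ whenever $1/g\le\delta$. On $[\delta/2,\delta]$ we have $R\prec e^{CT}2^{-D}\le B$.

Let $0<v\le\delta/2$ and $g=\lceil1/v\rceil$. Then $0\le v-1/g\le v^2$ and $1/g\ge v/2$. Bernstein's inequality $|R'(t)|\le4DS/\sqrt{t(\delta-t)}$ gives
\[
|R(v)-R(1/g)|\le8D\delta S\le S/2.
\]
It follows that $S\prec B$.

By the Bernstein-Walsh inequality, a polynomial of degree at most $4D$ which is bounded by $1$ on $[0,\delta]$ is $O(1)$ on the disc $|v|\le\delta/D^2$. So $R\prec B$ and $Q\prec1$ on this disc. Since $Q(0)=1$, both $|Q|$ and $|1-v/\delta|^D$ are at least $\frac12$ for $|v|\le c'/G$. There $P\prec B$, and so $p\prec B$.
\end{proof}

We apply the lemma to the very quantity that provides its hypothesis.

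\begin{proposition}\label{prop density}
For all $T\ge1$, $n\ge0$ and $g\ge n+2$,
\[
\mathcal D(T,g):=\frac1g\Egn\big[|\mu_X|(\omega_T)\big]\prec T^{-3/2}\max\{1,G/g\}^{3/4}.
\]
\end{proposition}
\begin{proof}
Fix $n$ and $T_0$. Let $A$ be the least constant for which the inequality holds for all $T\le T_0$ and $g\ge n+2$. It is finite, because $\mathcal D\prec1$ by \eqref{eq trivial bound}. We must bound $A$ by a universal constant.

Let $T\le T_0$ and take $\varphi=\omega_T$ in \eqref{eq def p}. By \eqref{eq p approx}, Lemma \ref{lem interpolation} applies with $B=C(1+A)T^{-3/2}$. Moreover $p(0)=2I(\omega_T)\prec T^{-3/2}$. Let $\Lambda$ be a large constant, and let the implied constants below be independent of it. For $g\ge\Lambda G$, the Schwarz lemma gives $p(1/g)-p(0)\prec B/\Lambda$, and $n/g\le T^{-2}$. So by Lemma \ref{lem variation},
\begin{equation}\label{eq improved}
\mathcal D(T,g)\prec(1+A/\Lambda)\,T^{-3/2}\qquad\text{if }g\ge\Lambda G(T).
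\end{equation}

For arbitrary $g\ge n+2$, put
\[
T'=T\min\Big\{1,\frac g{\Lambda G(T)}\Big\}^{1/2}.
\]
If $T'\ge1$, then $\Lambda G(T')\le\Lambda(T'/T)^2G(T)\le g$, so \eqref{eq improved} applies to $T'$. Hence
\[
\mathcal D(T,g)\prec\mathcal D(T',g)\prec(1+A/\Lambda)\,T'^{-3/2}.
\]
If $T'<1$, the same final bound follows from $\mathcal D\prec1$. Since $T'^{-3/2}\le\Lambda^{3/4}T^{-3/2}\max\{1,G/g\}^{3/4}$, we obtain
\[
A\le C\Lambda^{3/4}+C\Lambda^{-1/4}A.
\]
Taking $\Lambda\ge(2C)^4$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop master}
Let $\varphi$ be a test function of type $T\ge1$ with $\varphi\prec\omega_T$ on $\R$. If $g\ge CG$, then
\[
\Egn[\mu_X(\varphi)]=(2g-2+n)I(\varphi)+nJ(\varphi)+\cF_{01}+\frac{n^2}g\cF_{20}+O\big(E(T)+ge^{-T}\big),
\]
where $E(T)$ is defined in \eqref{eq def E}.
\end{proposition}
\begin{proof}
By Proposition \ref{prop density} and \eqref{eq p approx}, Lemma \ref{lem interpolation} applies with $B=CT^{-3/2}$, for every $n$. The coefficient of $v^2$ in $p$ is $\cF_{20}n^2+\cF_{11}n+\cF_{02}$. By Cauchy's estimates it is $O(T^{-3/2}G^2)$. Using this for $n=0,\lceil T\rceil,2\lceil T\rceil$, we find
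\[
\cF_{02}\prec T^{9/2},\qquad\cF_{11}\prec T^{7/2}.
\]
The terms of degree at least $3$ in $p(1/g)$ add up to $O(T^{-3/2}(G/g)^3)$. Multiply by $g$. Since $g\ge T^3$, we have $T^{-3/2}G^3/g^2\prec E(T)$, and the result follows.
\end{proof}

\section{Pants with two cusps}\label{sec pants}
Parametrize $P_L$ by $w=2\cosh\frac L4>2$, so that $\sinh\frac L2\,dL=2w\,dw$. Let $\iota(z)=-1/z$. The Hecke group generated by $\iota$ and $z\mapsto z+w$ has the fundamental domain
\[
\mathcal R=\{z=x+iy;\ |x|\le w/2,\ |z|\ge1\}.
\]
Its subgroup $\Gamma_w$ of index two, generated by the translation and its conjugate under $\iota$, uniformizes the surface $\tilde P_w$ obtained by attaching a funnel to $P_L$. We use the following standard facts.
\begin{itemize}
\item The critical exponent $\delta=\delta(w)$ lies in $(\frac12,1)$ \cite{Bea68}. The bottom of the spectrum of $\tilde P_w$ is a simple eigenvalue $\lambda(w)=\delta(1-\delta)$. Its eigenfunction is the Poisson transform of the Patterson-Sullivan measure, which has no atoms \cite{Sul84}, \cite[Chapter 14]{Bor16}.
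\item There is no other spectrum below $\frac14$, since $\chi(\tilde P_w)=-1$ \cite{BMM17}.
\item Consequently the Selberg zeta function $\cZ_w(s)=\prod_\gamma\prod_{k\ge0}(1-e^{-(s+k)\ell_\gamma})$ is holomorphic in $\re s>\frac12$, and its only zero there is a simple zero at $\delta$ \cite[Chapter 10]{Bor16}.
\end{itemize}

Given a cusp with its standard coordinate of period $1$, let $\mathbf h$ be the indicator function of the strip between heights $1$ and $2$. The first assertion below is known, with a full expansion \cite{Soa22}.

\begin{lemma}\label{lem ground state}
As $w\to\infty$, we have $w^2(\frac14-\lambda(w))\to1$. For large $w$, the normalized eigenfunction $e_w$ satisfies $\langle\mathbf h,e_w\rangle^2\ge c/w$ for either cusp.
\end{lemma}
\begin{proof}
Up to a scalar, the eigenfunction is
\[
e(z)=\int_\R\Big(\frac y{|z-\xi|^2}\Big)^\delta d\mathsf m(\xi).
\]
Here $\mathsf m$ is invariant under $\xi\mapsto\xi+w$ and satisfies $\mathsf m(\iota U)=\int_U|\xi|^{-2\delta}d\mathsf m$. For $w\ge3$ it is supported in $w\mathbb Z+[-\frac12,\frac12]$. Normalize $\mathsf m([-1,1])=1$. Then
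\[
1=\sum_{k\ne0}\int_{-1}^1|\xi+kw|^{-2\delta}d\mathsf m(\xi)=2\zeta(2\delta)\,w^{-2\delta}\,(1+O(1/w)).
\]
So $\zeta(2\delta)\to\infty$. With $\delta'=\delta-\frac12$, this gives $\delta'\to0$ and $\delta'w^{1+2\delta'}\to1$. Hence $\delta'w\to1$, which is the first assertion.

On $\mathcal R$ we have
\[
e(z)\prec\Big(\frac y{|z|^2}\Big)^\delta+y^\delta\sum_{k\ge1}(y^2+k^2w^2)^{-\delta}.
\]
The last sum is at most $\zeta(2\delta)w^{-2\delta}\prec1$. By comparison with an integral, it is also $O(y^{1-2\delta}/(w\delta'))$. So the second term is $O(\min\{y^\delta,y^{1-\delta}\})$, and its squared $L^2(\mathcal R)$ norm is $O(w/\delta')$. After the change of variable $\iota$, the squared norm of the first term is $\int_{|z|\le1}y^{2\delta-2}dx\,dy\prec1/\delta'$. Thus $\|e\|^2\prec w^2$.

The support of $\mathbf h$ is the part $w\le y\le2w$ of $\mathcal R$, which has area $\frac12$. There $e\ge c\,w^\delta\sum_{k\ge1}(kw)^{-2\delta}\ge c\sqrt w$. The two cusps are exchanged by $\iota$, so the second assertion follows.
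\end{proof}

\begin{lemma}\label{lem coefficients}
Let $\varphi$ be a test function of type $T\ge4$ with $\|\varphi\|\prec1$. For a universal constant $C_2$, the coefficients in Proposition \ref{prop master} satisfy
\begin{align*}
\cF_{01}&=\varphi(0)+O(T\|\varphi\|_++e^{-T}),\\
\cF_{20}&=\frac1{8\pi^2}\int_2^{C_2T}\varphi\big(\sqrt{\lambda(w)}\big)\,2w\,dw+O(T^5\|\varphi\|_++e^{-T}).
\end{align*}
\end{lemma}
\begin{proof}
In the formulas of Proposition \ref{prop sums} we may put back the lengths below $e^{-T}$ at a cost of $O(e^{-T})$. So we take $\psi=H$. Then
\[
\int_0^\infty H(\ell)\frac{4\sinh^2(\ell/2)}\ell\,d\ell=\int_0^Tf(t)\sum_{m\ge1}\frac{2\sinh^2(t/2m)}{m\sinh(t/2)}\,dt.
\]
The term $m=1$ is $2\sinh\frac t2$, and for $m\ge2$ the $m$-th term is at most $4m^{-3}$. Since $\varphi(0)=\int_0^T2\cosh\frac t2\,f(t)\,dt$, the first formula follows.

For the second, put $\Psi(L)=\sum_{\gamma\subset P_L}H(\ell_\gamma)$. We use the transfer operator on the Hardy space of the unit disc (see \cite{Soa22} and \cite[Chapter 15]{Bor16}):
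\[
\mathcal L_sF(z)=\sum_{k\ne0}\big((z+kw)^2\big)^{-s}F\Big(\frac{-1}{z+kw}\Big).
\]
The hyperbolic conjugacy classes of $\Gamma_w$ correspond to the sequences of non-zero integers $\mathbf k=(k_1,\dots,k_{2m})$, up to cyclic shifts by two places. The associated length satisfies $e^{-\ell_{\mathbf k}}\le\prod(|k_t|w-1)^{-2}$. The fixed point formula for traces gives, for large $\re s$,
\begin{equation}\label{eq log Z}
-\log\cZ_w(s)=\sum_{m\ge1}\frac1m\sum_{\mathbf k}\frac{e^{-s\ell_{\mathbf k}}}{1-e^{-\ell_{\mathbf k}}}=\sum_{m\ge1}\frac1m\tr\mathcal L_s^{2m}.
\end{equation}
Hence $\cZ_w(s)=\det(1-\mathcal L_s)\det(1+\mathcal L_s)$ for $\re s>\frac12$. We distinguish three ranges.

\emph{Case 1: $w\ge C_2T$.} Let $\sigma=\frac12+\frac1{2T}$. If $C_2$ is large, then
\[
\sum_{k\ne0}(|k|w-1)^{-2\sigma}\le CTw^{-1-1/T}\le\tfrac12.
\]
So the first series in \eqref{eq log Z} converges at $\sigma$ and is $O(T^2w^{-2-2/T})$. Since $f$ is supported in $[-T,T]$, the sum $|\Psi(L)|$ is at most $CT\|f\|_\infty$ times this series. The integral of $|\Psi|$ against $2w\,dw$ over this range is therefore $O(T^4\|\varphi\|_+)$.

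\emph{Case 2: $L\le e^{-2T}$.} By \eqref{eq geod count} and \eqref{eq H}, $\Psi(L)\prec e^T+\log\frac1L$. This range contributes $O(e^{-T})$ to both sides.

\emph{Case 3: $L\ge e^{-2T}$ and $w\le C_2T$.} For $\re s\ge\frac12+\frac1{4T}$ and the orthonormal basis $(z^j)_{j\ge0}$, we have $\|\mathcal L_sz^j\|\prec Te^{\pi|s|}(w-1)^{-j}$. Also $\log(w-1)\ge c\min\{1,L^2\}$. Hadamard's inequality gives
\[
\log|\cZ_w(s)|\le2\sum_{j\ge0}\log(1+\|\mathcal L_sz^j\|)\le C(|s|+\log T)^2(1+L^{-2}).
\]
By the maximum principle, $\log|\cZ_w(s)/(s-\delta)|$ has an upper bound of the same form for $\re s\ge\frac12+\frac1{2T}$. On the line $\re s=2$ we have $\log\cZ_w(s)\prec1+L^{-1}$ by \eqref{eq geod count}.

Apply the Borel-Carath\'eodory inequality to the holomorphic function $\log\frac{\cZ_w(s)}{s-\delta}$ on the discs of radius $\frac32-\frac1{2T}$ centered on that line. It yields
\begin{equation}\label{eq log derivative}
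\frac{\cZ_w'}{\cZ_w}(s)-\frac1{s-\delta}\prec T^3(1+|s|)^2(1+L^{-2})\qquad\text{for }\tfrac12+\tfrac1T\le\re s\le2.
\end{equation}

Let $\tilde f(s)=\varphi(\sqrt{s(1-s)})=\int f(t)e^{(s-1/2)t}dt$. By Fourier inversion,
\[
\Psi(L)=\frac1{2\pi i}\int_{\re s=2}\tilde f(s)\frac{\cZ_w'}{\cZ_w}(s)\,ds.
\]
By the Phragm\'en-Lindel\"of principle,
\[
\tilde f(s)\prec\|\varphi\|_+(1+|s|)^{-8}e^{T|\re s-1/2|}.
\]
Move the contour to $\re s=\frac12+\frac1T$ or $\frac12+\frac3T$, choosing a line at distance at least $\frac1T$ from $\delta$. If we cross $\delta$, we pick up the residue $\tilde f(\delta)=\varphi(\sqrt{\lambda(w)})$. If we do not, then $\tilde f(\delta)\prec\|\varphi\|_+$. In both cases \eqref{eq log derivative} gives
\[
\Psi(L)-\varphi\big(\sqrt{\lambda(w)}\big)\prec T^3\|\varphi\|_+(1+L^{-2}).
\]
The integral of $(1+L^{-2})\sinh\frac L2$ over this range is $O(T^2)$. This completes the proof.
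\end{proof}

\section{Proof of Theorems \ref{thm main-1} and \ref{thm count}}\label{sec proof-1}
Put
\[
\mathfrak m(\epsilon)=\int_2^\infty\mathbf 1_{\lambda(w)\le\frac14-\epsilon}\,2w\,dw.
\]
By Lemma \ref{lem ground state}, $\mathfrak m(\epsilon)\prec1/\epsilon$, and $\epsilon\,\mathfrak m(\epsilon)\to1$ as $\epsilon\to0$. So Theorem \ref{thm count} is the case $\theta=\frac12$ of the following.

\begin{proposition}\label{prop count}
For all $g\ge2$, $n\ge0$, $0<\epsilon<\frac14$ and $0<\theta\le\frac12$,
\[
\Egn[\cN(\epsilon)]\le\frac{n^2}{8\pi^2g}\,\mathfrak m\big((1-\theta)\epsilon\big)+C\,E\Big(\frac{\log g}{\theta\epsilon}\Big).
\]
\end{proposition}
\begin{proof}
Let $T=C\log g/(\theta\epsilon)$ with $C$ large, so that $e^{-T}\le g^{-100}$. Note that $\cN(\epsilon)\prec|\mu_X|(\omega_T)$.

If $g<n+2$, then \eqref{eq trivial bound} gives $\Egn[\cN(\epsilon)]\prec n\prec E(T)$. If $n+2\le g\le CG$, then Proposition \ref{prop density} gives
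\[
\Egn[\cN(\epsilon)]\prec gT^{-3/2}\left(\Big(\frac{T^3}g\Big)^2+\Big(\frac{T^2n}g\Big)^3\right)\le E(T).
\]

So assume $g\ge CG$. In particular $T,n\le g$. Take $\varphi$ from Lemma \ref{lem step} with $a^2=\frac14-\epsilon$ and $b^2=\frac14-(1-\theta)\epsilon$. Since $b-a\ge\theta\epsilon$, it has type $T$. Also $\|\varphi\|_+\le g^{-100}$, and $\varphi\prec\omega_T$ by \eqref{eq omega}.

By \eqref{eq trivial bound}, the interval $[\frac12,\infty)$ contributes $O(g^{-99})$ to $\Egn[\mu_X(\varphi)]$. Proposition \ref{prop master} and Lemma \ref{lem coefficients} now give
\[
\Egn\Big[\sum_{0\le\lambda<1/4}\varphi(\sqrt\lambda)\Big]=\varphi(0)+\frac{n^2}{8\pi^2g}\int_2^{C_2T}\varphi\big(\sqrt{\lambda(w)}\big)\,2w\,dw+O(E(T)).
\]
The term $\varphi(0)$ cancels the trivial eigenvalue. What remains on the left is at least $(1-g^{-100})\Egn[\cN(\epsilon)]$. The integral is at most $\mathfrak m((1-\theta)\epsilon)+O(g^{-98})$. The proposition follows.
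\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main-1}]
We may assume that $a(g)\ge1$ and $a(g)n^2/g\to0$. Put
\[
\epsilon=a(g)\frac{n^2}g+(\log g)^2\Big(g^{-2/9}+(n/g)^{2/7}\Big),\qquad T=\frac{\log g}\epsilon.
\]
Then $n^2/(g\epsilon)\le1/a(g)$, $T^{9/2}/g\le(\log g)^{-9/2}$ and $nT^{7/2}/g\le(\log g)^{-7/2}$. Moreover
\[
\epsilon\ge\Big((\log g)^2(n/g)^{2/7}\Big)^{7/9}\Big(\frac{n^2}g\Big)^{2/9}=(\log g)^{14/9}n^{2/3}g^{-4/9},
\]
so $n^3T^{9/2}/g^2\le(\log g)^{-5/2}$. By Theorem \ref{thm count} and Markov's inequality, $\cN(\epsilon)=0$ with probability tending to $1$.
\end{proof}

\section{Proof of Theorem \ref{thm main-2}}\label{sec proof-2}
In this section $g^{5/12}\log g\le n=o(\sqrt g)$ and
\[
\nu=\frac{n^2}{8\pi^2g}\to0.
\]
Implied constants may depend on the fixed parameters $t,\theta,k$. For a two-cusp pants $P\subset X$, let $w_P$ be its parameter. We compare the point processes
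\[
\Pi_g=\{\nu w_P^2;\ P\subset X\},\qquad\Xi_g=\Big\{\frac\nu{\frac14-\lambda};\ 0<\lambda<\frac14\Big\}.
\]
The pants with $\nu w_P^2\le t$ have boundary length at most $\ell$, where $e^{\ell/2}=t/\nu$.

\begin{lemma}\label{lem Poisson}
The process $\Pi_g$ converges in distribution to the Poisson process of intensity $1$ on $[0,\infty)$.
\end{lemma}
\begin{proof}
We use factorial moments, as in \cite{MP19}. Fix $t$, and let $\mathcal S$ be the set of pants with $\nu w_P^2\le t$. Let $I_1,\dots,I_k\subset[0,t]$ be intervals. By the integration formula and Lemma \ref{lem known}, the expected number of ordered tuples of pairwise disjoint pants with $\nu w_{P_i}^2\in I_i$ is
\[
\frac{n!}{2^k(n-2k)!}\int\frac{V_{g,n-k}(\bL,\mathbf 0)}{V_{g,n}}\,\bL\,d\bL=(1+o(1))\prod_{i=1}^k\int_{\nu w^2\in I_i}2\nu w\,dw\longrightarrow\prod_{i=1}^k|I_i|.
\]
Let $D_k$ be the number of ordered disjoint $k$-tuples in $\mathcal S$, and let $\mathcal B$ be the event that two members of $\mathcal S$ intersect. It suffices to show that $\Egn[D_k\mathbf 1_{\mathcal B}]\to0$ for each $k\ge0$. Indeed, the process which equals $\Pi_g\cap[0,t]$ outside $\mathcal B$, and is empty on $\mathcal B$, then has the right limiting factorial moments, and $\Probgn(\mathcal B)\to0$.

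Two distinct two-cusp pants intersect only if their boundaries cross. Let $D_k^*$ count the tuples in which some boundary is crossed by a simple closed geodesic of length at most $\ell$. Consider a disjoint tuple and an intersecting pair $P',P''$. Either the tuple is counted by $D_k^*$, or $P'$ is disjoint from it and can be appended. Hence $D_k\mathbf 1_{\mathcal B}\le D_k^*+D_{k+1}^*$.

For a tuple counted by $D_k^*$, the crossing geodesic contains an essential simple arc in $W=X\setminus\bigcup P_i$, of length at most $\ell$, with both ends on $\partial W$. The arc and the boundary components it meets span a pair of pants $Q\subset W$. Its three ends are of one of the following kinds:
\begin{enumerate}
\item two curves $\partial P_i,\partial P_j$, and a new curve of length at most $4\ell$;
\item one curve $\partial P_i$, a cusp, and a new curve of length at most $3\ell$;
\item one curve $\partial P_i$, and two new curves of total length at most $3\ell$.
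\end{enumerate}
Sum the volumes of $W\setminus Q$, with all lengths zero, over the possible orbits of $Q$. By Lemma \ref{lem known} the result is $O(g^{-k-1}V_{g,n})$ in cases (1) and (3), and $O(ng^{-k-1}V_{g,n})$ in case (2).

Now apply the integration formula and \eqref{eq upper}. Each $\partial P_i$ contributes $O(\ell^2)$ if it is adjacent to $Q$, and $O(e^{\ell/2})$ otherwise. The new curves contribute $O(e^{2\ell})$ in case (1), and $O(\ell e^{3\ell/2})$ in the other cases. Therefore
\[
\Egn[D_k^*]\prec\Big(\frac{n^2e^{\ell/2}}g\Big)^k\,\frac{\ell^4ne^\ell}g\prec\frac{g(\log g)^4}{n^3}\longrightarrow0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem existence}
Fix $t>0$ and $0<\theta<\frac14$. With probability tending to $1$, if $\Pi_g$ has a point in $[t,(1+\theta)t]$, then $\Xi_g$ has a point in $[(1-2\theta)t,(1+3\theta)t]$.
\end{lemma}
\begin{proof}
For $x\in[0,\frac12)$ write $\tau(x)=\nu/(\frac14-x^2)$. Taking the difference of two functions from Lemma \ref{lem step}, we get a test function $\varphi$ of type $T\asymp\nu^{-1}\log g$ with the following properties:
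\begin{itemize}
\item $|\varphi|\le1$ on $\R$, and $\|\varphi\|\prec1$;
\item $\varphi(x)\ge\frac12$ when $\tau(x)\in[(1-\theta)t,(1+2\theta)t]$;
\item $|\varphi(x)|\le2g^{-100}$ for $x\ge0$, unless $x<\frac12$ and $\tau(x)\in[(1-2\theta)t,(1+3\theta)t]$.
\end{itemize}
We may assume that $T\ge100\log g$ and that $T$ exceeds the boundary lengths of the pants considered. Note that $T\le n$, so
\[
G/g\asymp g(\log g)^2/n^3\to0.
\]

For a two-cusp pants $P\subset X$ with a chosen cusp, put
\[
A_X=\langle\varphi(\sqrt{\Delta_X})\mathbf h,\mathbf h\rangle,\qquad A_P=\langle\varphi(\sqrt{\Delta_{\tilde P}})\mathbf h,\mathbf h\rangle,
\]
where $\tilde P=\tilde P_{w_P}$. Both have absolute value at most $1$. Let
\[
F(X)=\sum(A_X-A_P)^2,
\]
summed over all pants with $\nu w_P^2\in[t,(1+\theta)t]$ and over their two cusps.

For these pants, Lemma \ref{lem ground state} gives $A_P\ge c/w_P-O(g^{-100})$, which is at least a constant times $\sqrt\nu$. If $\Xi_g$ has no point in the larger interval, then $A_X\prec g^{-100}$. So the probability that the lemma fails is $O(\nu^{-1}\Egn[F])$.

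We claim that $F$ is a statistic of type B and range $T$. On $\H$, the operator $\varphi(\sqrt\Delta)$ has a bounded radial kernel $k_\varphi$ which vanishes at distances greater than $T$. Unfold $A_X$ over the double cosets of the stabilizer of the cusp. The non-trivial double cosets correspond to the oriented geodesics $\alpha$ from the cusp to itself, and
\[
A_X=A_0+\sum_\alpha\Upsilon(\ell_\alpha).
\]
Here $A_0$ depends only on $\varphi$, and $\Upsilon(\ell)$ is the integral of $k_\varphi$ over the product of two lifted strips whose horoballs are at distance $\ell$. It vanishes for $\ell>T$. Each variable is confined to a set of area $O(e^{T/2})$, so $\Upsilon\prec e^T$. The same formula holds for $A_P$, with the sum restricted to $\alpha\subset P$. Thus $A_X-A_P=\sum_{\alpha\not\subset P}\Upsilon(\ell_\alpha)$, and squaring proves the claim.

Keep $F$, $T$ and $n$ fixed, and let the genus $g'$ vary. Since $F$ is at most eight times the number of pants in the sum, \eqref{eq upper} and \eqref{eq ratio} give
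\[
\frac1{g'}\,\mathbb E_{\rm WP}^{g',n}[F]\prec\frac{n^2}{\nu g'^2}\prec\frac g{g'^2}.
\]
Let $\cF$ be given by Proposition \ref{prop sums}. Lemma \ref{lem interpolation} applies to $p(v)=\cF(nv,v)$ with $B\asymp g/G^2+e^{-T}$. This function vanishes to order three at $0$. So
\[
\Egn[F]\prec g\Big(B\,(G/g)^3+e^{-T}\Big)\prec\frac Gg.
\]
The failure probability is therefore $O(G/(g\nu))=O(g^2(\log g)^2/n^5)$, which tends to $0$ because $\frac5{12}>\frac25$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main-2}]
We conclude by matching expected counts, as is done in \cite{W+26} at the critical scale. The number of points of $\Xi_g$ in $[0,t]$ is $\cN(\nu/t)$. If $T\asymp\nu^{-1}\log g$, then
\[
E(T)\prec\frac{g^{7/2}(\log g)^{9/2}}{n^9}+\frac{g^{5/2}(\log g)^{9/2}}{n^6}\longrightarrow0.
\]
So Proposition \ref{prop count}, with $\theta\to0$, gives
\[
\limsup_{g\to\infty}\Egn\big[\#(\Xi_g\cap[0,t])\big]\le t.
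\]
In particular the pairs $(\Pi_g,\Xi_g)$ are tight in the vague topology. Let $(\Pi,\Xi)$ be a subsequential limit.

By Lemma \ref{lem Poisson}, $\Pi$ is a Poisson process of intensity $1$, and so has no multiple points. Lemma \ref{lem existence}, applied to all rational $t$ and $\theta$, shows that almost surely every point of $\Pi$ is a point of $\Xi$. By Fatou's lemma, the expected number of points of $\Xi$ in $[0,t)$ is at most $t$, which is the expected number for $\Pi$. Hence $\Xi=\Pi$ almost surely, and $\Xi_g$ converges to the Poisson process.

Finally, $\SpG(X)>\frac14-tn^2/g$ if and only if $\Xi_g$ has no point in $[0,\frac1{8\pi^2t}]$. This gives the law of the gap.
\end{proof}

\begin{thebibliography}{HHMTWZ26}
\bibitem[AM23]{AM23} N. Anantharaman and L. Monk, \emph{Friedman-Ramanujan functions in random hyperbolic geometry and application to spectral gaps}, arXiv:2304.02678.
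\bibitem[AM25]{AM25} N. Anantharaman and L. Monk, \emph{Friedman-Ramanujan functions in random hyperbolic geometry and application to spectral gaps II}, arXiv:2502.12268.
\bibitem[BMM17]{BMM17} W. Ballmann, H. Matthiesen and S. Mondal, \emph{Small eigenvalues of surfaces of finite type}, Compos. Math. 153 (2017).
\bibitem[Bea68]{Bea68} A. F. Beardon, \emph{The exponent of convergence of Poincar\'e series}, Proc. London Math. Soc. 18 (1968).
\bibitem[Bor16]{Bor16} D. Borthwick, \emph{Spectral theory of infinite-area hyperbolic surfaces}, 2nd ed., Birkh\"auser, 2016.
\bibitem[Bus10]{Bus10} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 2010.
\bibitem[CGTvH24]{CGTvH} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel, \emph{A new approach to strong convergence}, arXiv:2405.16026.
\bibitem[CGvH24]{CGvH} C.-F. Chen, J. Garza-Vargas and R. van Handel, \emph{A new approach to strong convergence II. The classical ensembles}, arXiv:2412.00593.
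\bibitem[HHMTWZ26]{HHMTWZ} Y. He, W. Hide, D. Macera, J. Thomas, Y. Wu and H. Zhang, \emph{Nearly optimal spectral gaps for random hyperbolic surfaces with not many cusps}, arXiv:2612.03584.
\bibitem[HWX26]{HWX26} Y. He, Y. Wu and Y. Xue, \emph{Uniform spectral gaps for random hyperbolic surfaces with not many cusps}, arXiv:2602.08352.
\bibitem[Hid23]{Hid23} W. Hide, \emph{Spectral gap for Weil-Petersson random surfaces with cusps}, Int. Math. Res. Not. (2023).
\bibitem[HMT25]{HMT25} W. Hide, D. Macera and J. Thomas, \emph{Spectral gap with polynomial rate for Weil-Petersson random surfaces}, arXiv:2508.14874.
\bibitem[Hua26]{Hua26} G. Huang, \emph{Spectral gaps near one quarter for Weil-Petersson random surfaces with growing cusp number}, arXiv:2611.01477.
\bibitem[Iwa02]{Iwa02} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.
\bibitem[LW24]{LW24} M. Lipnowski and A. Wright, \emph{Towards optimal spectral gaps in large genus}, Ann. Probab. 52 (2024).
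\bibitem[MPvH25]{MPvH} M. Magee, D. Puder and R. van Handel, \emph{Strong convergence of uniformly random permutation representations of surface groups}, arXiv:2504.08988.
\bibitem[Mir07]{Mir07} M. Mirzakhani, \emph{Simple geodesics and Weil-Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. 167 (2007).
\bibitem[Mir13]{Mir13} M. Mirzakhani, \emph{Growth of Weil-Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).
\bibitem[MP19]{MP19} M. Mirzakhani and B. Petri, \emph{Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. 94 (2019).
\bibitem[MZ15]{MZ15} M. Mirzakhani and P. Zograf, \emph{Towards large genus asymptotics of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal. 25 (2015).
\bibitem[NWX23]{NWX23} X. Nie, Y. Wu and Y. Xue, \emph{Large genus asymptotics for lengths of separating closed geodesics on random surfaces}, J. Topol. 16 (2023).
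\bibitem[SW22]{SW22} Y. Shen and Y. Wu, \emph{Arbitrarily small spectral gaps for random hyperbolic surfaces with many cusps}, arXiv:2203.15681.
\bibitem[Soa22]{Soa22} L. Soares, \emph{Hecke triangle groups, transfer operators and Hausdorff dimension}, Ann. Henri Poincar\'e 23 (2022).
\bibitem[Sul84]{Sul84} D. Sullivan, \emph{Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups}, Acta Math. 153 (1984).
\bibitem[WLQ+26]{W+26} Q. Wang, Z. Li, B. Qiu, S. Wang, Y. Zhong, K. Chen and R. Xia, \emph{Uniform large-genus asymptotics of Weil-Petersson volumes}, arXiv:2610.35492.
\bibitem[WX22]{WX22} Y. Wu and Y. Xue, \emph{Random hyperbolic surfaces of large genus have first eigenvalues greater than $\frac3{16}-\epsilon$}, Geom. Funct. Anal. 32 (2022).
\end{thebibliography}

\end{document}
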